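\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\Ebb{\mathbb{E}}
\def\Nbb{\mathbb{N}}
\def\Rbb{\mathbb{R}}
\def\Zbb{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\let\epsilon\varepsilon
\let\phi\varphi

\title{Stochastic heat flows on fractals at and above spectral dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation with multiplicative space-time white noise on compact spaces whose heat kernel is of order $t^{-d_s/2}$ on the diagonal. The classical solution theory stops at spectral dimension $d_s=2$. We show that the equation can be renormalised when $d_s=2$, and also when $d_s-2$ is positive and small relative to the constants in the heat kernel bound. With an explicit position-dependent coupling, its discrete approximations converge to a non-deterministic flow of positive measures which does not depend on the law of the noise. This gives stochastic heat flows above the critical dimension, for example on products of Vicsek sets and for fractional Laplacians on p.c.f.\ fractals. We also exhibit transient directed polymers whose critical point equals their $L^2$ threshold and which are in strong disorder at that point.
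\end{abstract}

\section{Introduction}

The stochastic heat equation (SHE) with multiplicative noise on $\Rbb^n$ is
\begin{equation}\label{SHE}
\frac{\partial u}{\partial t}=Lu+\beta u\dot W,
\end{equation}
where $L$ is the Laplacian, $\dot W$ is space-time white noise and $\beta>0$. For $n=1$, It\^o calculus gives a continuous solution \cite{Wal}. For $n=2$ it does not, but one can regularise the noise and send $\beta$ to zero at the rate that makes the second moment critical \cite{BC}. Caravenna, Sun and Zygouras \cite{CSZ23} proved that this tuning produces a random measure-valued limit, the \emph{critical stochastic heat flow}; see also \cite{GQT,Tsa}. For $n\ge3$ the same tuning fails. In the lattice polymers that discretise \eqref{SHE}, the second moment blows up strictly before the disorder becomes relevant \cite{BT,BS10,BS11}. In between, formal expansions in dimension $2+\epsilon$ predict a non-Gaussian fixed point, which governs the roughening transition of the KPZ equation \cite{FT,Las}.

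On fractals this prediction can be tested literally. Hambly and Yang \cite{HY18} showed that on post-critically finite (p.c.f.) self-similar sets, the parameter that controls the SHE is the \emph{spectral dimension} $d_s$. They obtained H\"older continuous solutions of the additive equation from the fact that $d_s<2$. The number $d_s$ need not be an integer, and products and fractional powers of their Laplacians have spectral dimensions on both sides of two. We prove that \eqref{SHE} still has a canonical non-trivial solution at $d_s=2$ and somewhat beyond. The only quantitative information we use is a two-sided bound for the heat kernel on the diagonal.

Earlier work on multiplicative equations on fractals includes \cite{HY17,BCH,BCCK,FSY}. For white noise it requires $d_s<2$. Singular equations with additive noise are treated in \cite{CY26}. On hierarchical diamond lattices, where renormalisation is an exact recursion, the critical fixed point was studied in \cite{DG} and a marginal scaling limit was constructed in \cite{Cla}. Equations driven by L\'evy noise can be solved in every dimension \cite{BCL}, but their solutions jump in time. To our knowledge, no continuous stochastic heat flow has previously been constructed for a heat semigroup with $d_s>2$.

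Several of our tools come from the planar theory. The resolvent formula for two particles is that of point interactions \cite{DFT,GQT}. Grouping collisions into runs of a single pair follows \cite{CSZ19,CZ}. Exchanging one time slab at a time, in the manner of Lindeberg, is the method of Tsai \cite{Tsa}. We add two observations. First, a suitable position-dependent coupling turns the renormalised two-particle operator into a Markov jump form, so that translation invariance is not needed. Second, the small factor that a logarithm provides in the plane is provided here by $d_s-2$. It remains of the same order at every scale, and this is enough to control fourth moments.

The rest of this section gives the setting and the two main theorems. Section \ref{second} finds the limit of the second moment, and Section \ref{fourth} bounds fourth moments. The flow is constructed in Section \ref{limit}. Section \ref{critical} shows that our coupling is the true critical one and treats directed polymers.

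\subsection{Description of the problem}

Let $F$ be a compact metric space and $\mu$ a Borel probability measure on $F$ with full support. Let $P_t=e^{tL}$ be a $\mu$-symmetric Feller semigroup with $P_t1=1$ and with continuous densities $p_t(x,y)$. We assume that there are constants $c_*,t_0>0$ and $K\ge1$ such that
\begin{equation}\label{diag}
c_*t^{-d_s/2}\le p_t(x,x)\le Kc_*t^{-d_s/2},\qquad x\in F,\ 0<t\le t_0.
\end{equation}
We write $\nu=d_s/2$ and $\alpha=\nu-1$. The inner product of $L^2(F^j,\mu^{\otimes j})$ is denoted by $\langle\cdot,\cdot\rangle$. For a measure $Z$ on $F^2$ we put $\langle f,Zg\rangle=\iint f(x)g(y)Z(dx,dy)$.

\begin{defn}\label{noise}
Let $n$ be a positive function on $F$. A \emph{noise of density $n$} is a random linear functional $\xi$ on bounded integrable functions, with finite fourth moments, such that for $j\le4$ the joint cumulant of $\xi(f_1),\dots,\xi(f_j)$ is $\int f_1\cdots f_j\,\kappa_j\,d\mu$, where
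\[
\kappa_1=1,\qquad \kappa_2=1/n,\qquad 0\le\kappa_j\le 40\,n^{1-j}\quad(j=3,4).
\]
\end{defn}

The \emph{Gaussian noise} is $\mu$ plus $n^{-1/2}$ times a white noise on $F$. The \emph{Poisson noise} is $\sum_i\delta_{y_i}/n(y_i)$, where $(y_i)$ is a Poisson process of intensity $n\,d\mu$.

Fix $\lambda>0$. For a time step $h>0$ define
\begin{equation}\label{coupling}
n_h(x)=\sum_{k=1}^\infty e^{-\lambda kh}p_{2kh}(x,x).
\end{equation}
Let $\xi_1,\xi_2,\dots$ be independent copies of a noise of density $n_h$. Let $A_k$ be the random symmetric operator with kernel $A_k(x,y)=\xi_k\big(p_{h/2}(x,\cdot)p_{h/2}(\cdot,y)\big)$, and set
\begin{equation}\label{scheme}
Z^h_{s,t}=A_{\lfloor t/h\rfloor}\cdots A_{\lfloor s/h\rfloor+2}A_{\lfloor s/h\rfloor+1},
\end{equation}
an empty product being the identity. With Gaussian noise,
\[
A_k=P_{h/2}\big(1+\beta_h\,(W(kh)-W(kh-h))\big)P_{h/2},\qquad \beta_h=(hn_h)^{-1/2},
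\]
where $W$ is a cylindrical Wiener process. So \eqref{scheme} is the usual splitting scheme for \eqref{SHE} with coupling $\beta_h(x)$. With Poisson noise it is a directed polymer with non-negative weights.

If $d_s<2$, then $\beta_h^{-2}$ converges to a multiple of the diagonal of the resolvent density used in \cite{HY18}. It diverges like $\log(1/h)$ if $d_s=2$ and like $h^{-\alpha}$ if $d_s>2$.

\begin{thm}\label{main}
There is an absolute constant $\epsilon_0>0$ with the following property. Suppose that \eqref{diag} holds with
\begin{equation}\label{small}
0\le K(d_s-2)\le\epsilon_0 .
\end{equation}
Then for each $\lambda>0$ there is a family $(Z_{s,t})_{0\le s<t}$ of random finite positive measures on $F^2$ such that the following hold.
\begin{enumerate}
\item For every choice of the noises, $\langle f,Z^h_{s,t}g\rangle\to\langle f,Z_{s,t}g\rangle$ as $h\to0$, in the sense of finite-dimensional distributions in $(s,t,f,g)$ with $f,g\in C(F)$.
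\item The family is stationary in time, and its values on non-overlapping intervals are independent. For $r<s<t$ and $f,g\in C(F)$,
\[
\langle f,Z_{r,t}g\rangle=\lim_{\eta\to0}\int_{F^4} f(x)\,Z_{s,t}(dx,dy)\,p_\eta(y,y')\,Z_{r,s}(dy',dx')\,g(x')\quad\text{in mean square}.
\]
\item $\langle f,Z_{0,t}g\rangle$ has mean $\langle f,P_tg\rangle$, a finite fourth moment, and second moment $\langle f^{\otimes2},Q_tg^{\otimes2}\rangle$, where $Q$ is the semigroup of Proposition \ref{two}. The total mass $\langle1,Z_{0,t}1\rangle$ has positive variance for every $t>0$, and its second moment grows at exponential rate $\lambda$.
\item For non-negative $g\in C(F)$, the measure-valued process $u_t=\int Z_{0,t}(\cdot,dy)g(y)$, with $u_0=g\mu$, has a weakly continuous version.
\end{enumerate}
\end{thm}

The composition rule in (2) is understood in the same way as for the planar flow \cite{CM}.

\begin{exmp}
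\begin{enumerate}
\item ($d_s=2$.) Here \eqref{small} holds for every $K$. This covers closed Riemannian surfaces. It also covers uniformly elliptic divergence-form operators with bounded measurable coefficients on the two-dimensional torus.

\item (Fractional Laplacians.) Let $L_N$ be the Neumann Laplacian on any of the p.c.f.\ sets of \cite{HY18}, with spectral dimension $d\in[1,2)$. Its heat kernel $q_t$ satisfies $ct^{-d/2}\le q_t(x,x)\le C(1+t^{-d/2})$ for all $t>0$, see \cite{HK,Kum}. For $0<a<1$ the heat kernel of $L=-(-L_N)^a$ is $\Ebb[q_{t^{1/a}S}]$, where $S$ is a positive $a$-stable variable. Hence \eqref{diag} holds with $d_s=d/a$ and $K=2C/c$, and this $K$ does not depend on $a$. The theorem therefore applies for all $a$ in a non-trivial interval $[a_0,d/2]$.

\item (Diffusions with $d_s>2$.) For odd $N\ge3$, cut a square into $N^2$ equal squares, keep the $2N-1$ on the diagonals, and iterate. The resulting Vicsek set $V_N$ is a p.c.f.\ tree. Its resistance metric is the path metric, which we normalise to have diameter one, and $d_H=\log(2N-1)/\log N$.

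If $N^{-k-1}<r\le N^{-k}$, a ball of radius $r$ has the mass of about $rN^{k+1}$ cells of level $k+1$. As $N^{d_H-1}<2$, this mass is comparable to $r^{d_H}$ with absolute constants. The constants in the on-diagonal estimates of \cite{Kum} depend only on such volume bounds. So Brownian motion on $V_N\times V_N$ satisfies \eqref{diag} with $K$ independent of $N$ and
\[
d_s=\frac{4d_H}{d_H+1}>2 .
\]
Since $d_H\to1$, the theorem applies for all large $N$.
\end{enumerate}
\end{exmp}

Our moment bound also locates the phase transition of the long-range polymers of \cite{Com}, when the walk is only just transient. For $0<\gamma<1$ let $S$ be the random walk on $\Zbb$ with transition operator $\exp(-(-\Delta)^{\gamma/2})$. It has spectral dimension $2/\gamma$. Let $\omega(k,y)$ be independent standard Gaussian variables, and put
\[
W_m(x)=\mathbf E_x\Big[\prod_{k=1}^m e^{\beta\omega(k,S_k)-\beta^2/2}\Big],
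\]
where $\mathbf E_x$ averages over the walk started at $x$. This is a positive martingale in $m$. \emph{Strong disorder} means that its limit is zero almost surely. Let $\beta_c$ be the infimum of the $\beta$ with strong disorder. Let $\beta_2>0$ be the supremum of the $\beta$ for which the martingale is bounded in $L^2$.

\begin{thm}\label{polymer}
There is $\gamma_0<1$ such that for $\gamma\in(\gamma_0,1)$ strong disorder holds if and only if $\beta\ge\beta_2$. In particular $\beta_c=\beta_2$, and strong disorder holds at $\beta_c$.
\end{thm}

Both conclusions are false for the simple random walk on $\Zbb^n$, $n\ge3$. There $\beta_c>\beta_2$ \cite{BT,BS10,BS11}, and weak disorder holds at $\beta_c$ \cite{JL24,JL25}. So some upper bound on $d_s$ should be needed in Theorem \ref{main}. We do not find the optimal one, and we have not tried to make $\epsilon_0$ large.

\section{Second moments}\label{second}

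Let $M_j=\Ebb[A_1^{\otimes j}]$. By independence, $\Ebb[(A_m\cdots A_1)^{\otimes j}]=M_j^m$. In this section we find the limit of $M_2^m$. We assume only that $2\le d_s<4$, and we take $z>\lambda$.

\subsection{A jump form on the diagonal}

Let $J_z$ be the operator on $L^2(F)$ with kernel $\sum_{k\ge1}e^{-zkh}p_{kh}(x,y)^2$, and let $D_z^h=h(n_h-J_z)$. Define
\[
j_t(f)=\frac12\iint p_t(x,y)^2\big(f(x)-f(y)\big)^2\mu(dx)\mu(dy).
\]
Since $\int p_t(x,y)^2\mu(dy)=p_{2t}(x,x)$, the choice \eqref{coupling} gives
\begin{equation}\label{Dh}
\begin{split}
\langle f,D_z^hf\rangle&=h\sum_{k\ge1}e^{-zkh}j_{kh}(f)+\int k_z^hf^2\,d\mu,\\
k_z^h(x)&=h\sum_{k\ge1}(e^{-\lambda kh}-e^{-zkh})p_{2kh}(x,x).
\end{split}
\end{equation}
The divergent parts of $hn_h$ and $hJ_z$ have cancelled, and what remains is non-negative.

\begin{defn}
Let $k_z(x)=\int_0^\infty(e^{-\lambda t}-e^{-zt})p_{2t}(x,x)\,dt$. Let $D_z$ be the self-adjoint operator of the form
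\[
\mathcal E_z(f)=\int_0^\infty e^{-zt}j_t(f)\,dt+\int k_zf^2\,d\mu,
\]
whose domain consists of all $f\in L^2(F)$ for which it is finite.
\end{defn}

By \eqref{diag} and $\nu<2$, the function $k_z$ is bounded above and away from zero. The form is closed, because it is an increasing limit of bounded forms. It is densely defined, because $j_t(f)\le Ct^{1-\nu}\|(-L)^{1/2}f\|^2$ for small $t$.

\begin{lem}\label{forms}
As $h\to0$, the operators $(D_z^h)^{-1}$ are uniformly bounded and converge weakly to $D_z^{-1}$.
\end{lem}
\begin{proof}
The map $t\mapsto p_t$ is continuous on $(0,\infty)$ in the supremum norm. With \eqref{diag} this shows that $k^h_z\to k_z$ uniformly, which gives the uniform bound.

Let $(\phi_a,\lambda_a)$ be an orthonormal eigenbasis of $-L$. Since $2j_t(f)$ is the squared Hilbert--Schmidt norm of the commutator of $P_t$ with multiplication by $f$,
\[
j_t(f)=\frac12\sum_{a,b}(e^{-t\lambda_a}-e^{-t\lambda_b})^2\Big(\int f\phi_a\phi_b\,d\mu\Big)^2.
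\]
Writing $e^{-t\lambda_a}-e^{-t\lambda_b}=\int_{\lambda_a}^{\lambda_b}te^{-tr}dr$, we see that $j_t\le4j_s$ when $t/2\le s\le t$. So the Riemann sums in \eqref{Dh} converge by domination, and $\langle f,D_z^hf\rangle\to\mathcal E_z(f)$ whenever the limit is finite. The formula
\[
\langle g,(D^h_z)^{-1}g\rangle=\sup_f\big(2\langle f,g\rangle-\langle f,D^h_zf\rangle\big)
\]
then gives $\liminf_h\langle g,(D_z^h)^{-1}g\rangle\ge\langle g,D_z^{-1}g\rangle$.

Conversely, let $D_{z,\eta}$ be the bounded operator obtained by restricting the first integral in $\mathcal E_z$ to $t\ge\eta$. The corresponding Riemann sums converge in norm, so $D_z^h\ge D_{z,\eta}-o(1)$. Hence $\limsup_h\langle g,(D_z^h)^{-1}g\rangle\le\langle g,D_{z,\eta}^{-1}g\rangle$. As $\eta\downarrow0$ the right side tends to $\langle g,D_z^{-1}g\rangle$, by the monotone convergence theorem for increasing closed forms \cite{Sim}. Polarisation finishes the proof.
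\end{proof}

\subsection{The two-particle semigroup}

Define $B_t:L^2(F^2)\to L^2(F)$ by $B_t\Phi(y)=(P_t^{\otimes2}\Phi)(y,y)$. The operator $B_tB_t^*$ has kernel $p_{2t}(x,y)^2$, with row sums $p_{4t}(x,x)$. So $\|B_t\|\le C(t\wedge1)^{-\nu/2}$. Each $B_t$ is compact, and $t\mapsto B_t$ is norm continuous on $(0,\infty)$. Therefore $S_z=\int_0^\infty e^{-zt}B_t\,dt$ is a compact operator.

\begin{prop}\label{two}
There is a strongly continuous self-adjoint semigroup $Q_t$ on $L^2(F^2)$ with resolvent
\begin{equation}\label{resolvent}
\int_0^\infty e^{-zt}Q_t\,dt=\int_0^\infty e^{-zt}P_t^{\otimes2}\,dt+S_z^*D_z^{-1}S_z,\qquad z>\lambda .
\end{equation}
If $h\to0$ and $mh\to t>0$, then $M_2^m\to Q_t$ in operator norm. Moreover $\langle1,Q_t1\rangle>1$ for all $t>0$, and $t^{-1}\log\langle1,Q_t1\rangle\to\lambda$ as $t\to\infty$.
\end{prop}
\begin{proof}
Definition \ref{noise} gives $M_2=P_h^{\otimes2}+B_{h/2}^*n_h^{-1}B_{h/2}$. Put $G=\sum_{k\ge0}e^{-zkh}P_{kh}^{\otimes2}$ and $S^h=hB_{h/2}G$. Then $e^{-zh}B_{h/2}GB_{h/2}^*=J_z$, so the Woodbury identity reads
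\begin{equation}\label{woodbury}
R^h:=h(I-e^{-zh}M_2)^{-1}=hG+e^{-zh}(S^h)^*(D_z^h)^{-1}S^h .
\end{equation}
The right side is positive definite for every $z>\lambda$. Hence $0\le M_2\le e^{\lambda h}$.

The Riemann sums $hG$ and $S^h$ converge in norm to $\int e^{-zt}P_t^{\otimes2}dt$ and $S_z$ respectively. Since $S_z$ is compact, Lemma \ref{forms} shows that $R^h$ converges in norm to the right side of \eqref{resolvent}. Call this limit $R$. It is injective, because it dominates the free resolvent.

Now $M_2^m=F_{h,m}(R^h)$, where $F_{h,m}(r)=e^{zmh}(1-h/r)_+^m$. These functions converge to $e^{zt-t/r}$ uniformly on bounded subsets of $[0,\infty)$. So $M_2^m$ converges in norm to $Q_t=\exp(t(z-R^{-1}))$. The limit cannot depend on $z$, and it satisfies \eqref{resolvent}.

Let $V(t)=\langle1,Q_t1\rangle-1$. This function is real analytic on $(0,\infty)$. It is non-negative and non-decreasing, being a limit of variances of the martingales $\langle1,A_m\cdots A_11\rangle$. Since $S_z1=1/z$,
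\[
\int_0^\infty e^{-zt}V(t)\,dt=z^{-2}\langle1,D_z^{-1}1\rangle\ge z^{-2}\Big(\int k_z\,d\mu\Big)^{-1}.
\]
So $V$ is not identically zero, and therefore it is positive on $(0,\infty)$. The Laplace transform is finite for $z>\lambda$ and diverges as $z\downarrow\lambda$. As $1+V$ is log-convex, the last assertion follows.
\end{proof}

\section{Fourth moments}\label{fourth}

Convergence of variances does not show that the limit is random, since the variance could be carried by rare events. We exclude this by bounding fourth moments.

\subsection{Diagrams and runs}\label{diagrams}

For later use we work here in greater generality. Let $\mu$ be $\sigma$-finite, let $p_t$ be the kernel of a symmetric sub-Markov semigroup, and let $\xi$ be a noise of any density $n$. Define $A_k$ and $M_4$ as before. Let $\nu=1+\alpha$ with $0\le\alpha\le\theta$, where $\theta=1/20$. In this subsection $C$ denotes absolute constants.

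\begin{defn}
For $y_0\in F$, let $U_{y_0}$ be the measure on $\{0,h,2h,\dots\}$ given by
\[
U_{y_0}=\frac1{n(y_0)}\sum_{r\ge0}\ \sum_{k_1,\dots,k_r\ge1}\delta_{(k_1+\dots+k_r)h}\int\prod_{i=1}^r\frac{p_{k_ih}(y_{i-1},y_i)^2}{n(y_i)}\,\mu(dy_i).
\]
\end{defn}

This is the weight of a string of collisions between two given particles, starting at $y_0$, as a function of its duration.

\begin{lem}\label{laplace}
If $n(y)-\sum_{k\ge1}e^{-zkh}p_{2kh}(y,y)\ge a>0$ for all $y$, then $\int e^{-zv}U_y(dv)\le1/a$ for all $y$.
\end{lem}
\begin{proof}
The Laplace transform is the increasing limit of the iterates of $f\mapsto(1+J_zf)/n$ started from $0$. The hypothesis says that this monotone map sends the constant $1/a$ to a function bounded by $1/a$.
\end{proof}

We make two assumptions, for some constants $C_*>0$ and $\delta\le1$:
\begin{align}
p_t(x,y)&\le C_*t^{-\nu}&&\text{for all }t>0\text{ and }x,y\in F,\label{Ha}\\
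C_*U_y([0,v])&\le\delta hv^\alpha&&\text{for all }v\ge h\text{ and }y\in F.\label{Hb}
\end{align}
Since $U_y(\{0\})=1/n(y)$, the second implies
\begin{equation}\label{Hc}
1/n\le\delta h^\nu/C_* .
\end{equation}

Fix $m\ge1$ and let $T=mh$. A \emph{diagram} is a sequence $(\pi_1,\dots,\pi_m)$ of partitions of the set $\{1,2,3,4\}$ of \emph{particles}. Step $k$ takes place at time $(k-\frac12)h$. A block of $\pi_k$ with $j\ge2$ elements is a \emph{vertex}, and it has a position $y$ that is integrated against $\kappa_j(y)\mu(dy)$. Particle $i$ starts at $x_i$ at time $0$, visits the vertices that contain it, and ends at $x_i'$ at time $T$. A leg of this journey that goes from $y$ to $y'$ in time $t$ contributes a \emph{line} $p_t(y,y')$ of \emph{length} $t$.

By the moment-cumulant formula and the semigroup property, the kernel of $M_4^m$ is the sum over all diagrams of these non-negative integrals. We shall estimate $M_4^m1$, so the points $x_i'$ are integrated and each final line contributes at most one.

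Call a step \emph{active} if it has a vertex, and \emph{simple} if it has just one vertex and that vertex is a pair. We cut the list of active steps into \emph{runs}. An active step that is not simple forms a \emph{multiple run} by itself. A \emph{pair run} is a maximal string of successive active steps that are simple and involve the same pair.

The \emph{duration} $v$ of a run is the time between its first and last steps. Its \emph{gap} $u\ge h/2$ is the time from the end of the previous run, or from time $0$, to its first step. Its \emph{lag} is $\ell=u+v$ for a pair run, and $\ell=0$ for a multiple run. The reason for this definition is the following fact:
\begin{equation}\label{fact}
\begin{gathered}
\text{if a run of lag $\ell$ is followed by a run with gap $u$, then some line}\\
\text{entering a vertex at the first step of the latter has length at least $\ell+u$.}
\end{gathered}
\end{equation}
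After a multiple run this is trivial. After a pair run, the next active step involves a particle outside the pair, and that particle met no vertex during the pair run or its gap.

Define
\[
\Theta(\ell)=\Big(\frac{2T}{\ell+h}\Big)^{\alpha+\theta},\qquad w(u)=\delta C_*^{-1}h\,T^{\alpha+\theta}u^{-\theta}.
\]
Note that $\Theta(\ell)\ge1$ for $\ell\le T$.

\begin{prop}\label{runs}
There is an absolute constant $\delta_0>0$ such that the following hold if \eqref{Ha} and \eqref{Hb} hold with $\delta\le\delta_0$.
\begin{enumerate}
\item Fix the starting points, and fix a diagram up to the end of a run of lag $\ell$, together with the positions of its vertices. Then the sum over all continuations of the integral of all remaining factors is at most $2\Theta(\ell)$.
\item With $u$ ranging over $\{h/2,3h/2,\dots\}\cap[0,T]$,
\begin{equation}\label{pointwise}
M_4^m1(x_1,\dots,x_4)\le1+C\sum_{i<j}\sum_uw(u)\,p_{2u}(x_i,x_j).
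\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We prove (1) by backward induction on the time at which the given run ends. The continuation with no further run contributes at most $1$. Otherwise, fix the gap $u$ of the next run and the partition at its first step, for which there are at most $14$ choices. Select a line as in \eqref{fact} and bound it by $C_*(\ell+u)^{-\nu}$. We claim that all other factors, summed over the rest of the diagram, contribute at most $Cw(u)$.

Suppose that the next run is a pair run. The position $y$ of its first vertex is integrated using the other incoming line, at cost at most $1$. By the induction hypothesis and \eqref{Hb}, the rest is at most
\[
\sup_y\int2\Theta(u+v)\,U_y(dv)\le2\sum_{i\ge0}\Theta(2^iu)\sup_yU_y([0,2^{i+1}u])\le Cw(u)\sum_{i\ge0}2^{-i\theta}.
\]

Suppose instead that it is a multiple run, and let $e\in\{2,3\}$ be the sum of $|B|-1$ over its vertices $B$. At each vertex we integrate the position using one incoming line other than the selected one. This leaves $e-1$ incoming lines, each at most $C_*u^{-\nu}$. By \eqref{Hc}, the product of the cumulants is at most $40(\delta h^\nu/C_*)^e$. With the induction hypothesis we obtain the bound
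\[
C\delta C_*^{-1}h^\nu(h/u)^{\nu(e-1)}\Theta(0)\le C\delta C_*^{-1}h\,T^{\alpha+\theta}h^{-\theta}(h/u)^\nu\le Cw(u).
\]
This proves the claim. Both estimates are valid for all $u\ge h/2$.

It remains to sum over $u\in h\Nbb$. We have
\[
h\sum_u(\ell+u)^{-\nu}u^{-\theta}\le C\int_0^\infty(\ell+h+s)^{-1-\alpha}s^{-\theta}\,ds\le C(\ell+h)^{-\alpha-\theta}.
\]
So the sum over all continuations is at most $1+C\delta\Theta(\ell)$. This is at most $2\Theta(\ell)$ if $\delta_0$ is small, which proves (1).

For (2), treat the first run in the same way, with one change. Choose two particles $i,j$ in a common vertex of its first step, and integrate their two lines together using $\int p_u(x_i,y)p_u(x_j,y)\mu(dy)=p_{2u}(x_i,x_j)$. The other factors contribute at most $Cw(u)$, as above.
\end{proof}

\subsection{The moment estimates}

We return to the setting of Theorem \ref{main} and fix
\[
\epsilon_0=\min(\delta_0/100,\,1/10).
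\]
Then \eqref{small} implies $\alpha\le\theta$. From now on constants may depend on $F$, $L$, $\lambda$ and a finite time horizon, but not on $h$ or on the law of the noise.

\begin{lem}\label{damped}
Assume \eqref{small}. There is $\zeta>0$ such that for all small $h$, the kernel $e^{-\zeta t}p_t$ and the density $n_h$ satisfy \eqref{Ha} and \eqref{Hb} with $C_*=Kc_*$ and $\delta=100\epsilon_0$.
\end{lem}
\begin{proof}
We have $p_t(x,y)\le C_*(t\wedge t_0)^{-\nu}$, so \eqref{Ha} holds once $\zeta\ge\nu/t_0$.

Let $t_1=\min(t_0/2,1/(2\lambda))$ and $h\le v\le t_1/3$. In the sum \eqref{Dh} defining $k^h_{1/v}$, keep only the terms with $2v\le kh\le t_1$. For these, $e^{-\lambda kh}-e^{-kh/v}\ge2/5$, so
\[
k^h_{1/v}\ge\frac{c_*}{10}\int_{3v}^{t_1}t^{-\nu}dt=\frac{c_*}{10}\,v^{-\alpha}\int_3^{t_1/v}s^{-\nu}ds .
\]
As $v\to0$, the last integral tends to infinity if $\alpha=0$. Otherwise it tends to $3^{-\alpha}/\alpha$, which is at least $2K/(3\epsilon_0)$ by \eqref{small}. Hence there is $v_0\le t_0/(2\nu)$ such that
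\[
k^h_{1/v}\ge\frac{C_*}{30\epsilon_0}v^{-\alpha}\qquad\text{for }h\le v\le v_0 .
\]

Take $\zeta=1/(2v_0)$. Damping the kernel replaces $U_y(dr)$ by $e^{-r/v_0}U_y(dr)$. For $v\ge h$, put $v'=v\wedge v_0$. By Lemma \ref{laplace}, the damped measure gives $[0,v]$ mass at most
\[
e\int e^{-r/v'}U_y(dr)\le\frac{eh}{\min k^h_{1/v'}}\le\frac{100\epsilon_0}{C_*}\,hv^\alpha .\qedhere
\]
\end{proof}

Let $N_m=\Ebb[(A_m\cdots A_1-P_{mh})^{\otimes4}]$. By inclusion-exclusion, $N_m$ is the sum of those diagrams in which every particle belongs to some vertex. Thus its kernel is non-negative and is bounded by that of $M_4^m$. It is symmetric, since the $A_k$ are symmetric and identically distributed.

\begin{prop}\label{moments}
Assume \eqref{small}. For small $h$, and for $T=mh$ in a bounded interval,
\[
\|M_4^m1\|_{L^9(F^4)}\le C,\qquad\langle1,N_m1\rangle\le CT^2 .
\]
\end{prop}
\begin{proof}
Damping changes both quantities by the factor $e^{-4\zeta T}$, so by Lemma \ref{damped} we may use Proposition \ref{runs}. Interpolation between $L^1$ and $L^\infty$ gives $\|p_{2u}\|_{L^9(F^2)}\le Cu^{-8\nu/9}$. The first bound now follows from \eqref{pointwise}, because $8\nu/9+\theta<1$.

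For the second bound, all four starting points are integrated against $\mu$. We divide the diagrams of $N_m$ into two classes.

In the first class, the first run involves all four particles. It is then a multiple run with $e\ge2$, and its incoming lines integrate to at most $1$. There are $m$ possible times for it. By \eqref{Hc} and Proposition \ref{runs}(1), this class contributes at most
\[
Cm\,h^{2\nu}\,\Theta(0)\le CT^{2\nu}m^{\theta-\nu}\le CT^{2\nu}.
\]

In the second class, some later run contains a \emph{new} particle, meaning one that belongs to no earlier vertex. At the first such run we may take the line of a new particle as the selected line in \eqref{fact}. Its starting point occurs nowhere else. Integrating over that point bounds the line by
\[
1\le\rho\cdot C_*(\ell+u)^{-\nu},\qquad\text{where }\rho=T^\nu/C_* .
\]
We claim that the continuations which contain a new particle contribute at most $2\rho\,\Theta(\ell)$. This follows by the same induction as Proposition \ref{runs}(1). If the next run has a new particle, we gain $\rho$ from its line and apply Proposition \ref{runs}(1) to what follows. If it has none, we gain $\rho$ from the induction hypothesis. The empty continuation does not occur.

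Treating the first run as in \eqref{pointwise}, and using $\iint p_{2u}\,d\mu\,d\mu\le1$, we find that the second class contributes at most $C\rho\sum_uw(u)\le CT^{2\nu}$. Since $\nu\ge1$, the proof is complete.
\end{proof}

\begin{cor}\label{influence}
Under the same assumptions, let $\phi$ and $\psi$ be random elements of $L^2(F)$ whose norms have finite fourth moments. Suppose that $\phi$, $\psi$ and $Z=A_m\cdots A_1$ are independent, and that $\Phi=\Ebb[\phi^{\otimes4}]$ and $\Psi=\Ebb[\psi^{\otimes4}]$ have $L^9$ norm at most $C'$. Then
\[
\Ebb\big[\langle\phi,(Z-\Ebb Z)\psi\rangle^4\big]\le C(mh)^{3/2},
\]
where $C$ also depends on $C'$.
\end{cor}
\begin{proof}
The left side equals $\langle\Phi,N_m\Psi\rangle$. As $N_m$ has a non-negative symmetric kernel, this is at most $\frac12\int(\Phi^2+\Psi^2)N_m1$. By H\"older's inequality and Proposition \ref{moments},
\[
\int\Phi^2N_m1\le\Big(\int N_m1\Big)^{3/4}\Big(\|\Phi\|_9^8\,\|M_4^m1\|_9\Big)^{1/4}\le C(mh)^{3/2}.
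\]
The same holds for $\Psi$.
\end{proof}

\section{Convergence (and universality)}\label{limit}

Throughout this section we assume \eqref{small}. We first compare two approximations with different time steps and possibly different noises.

\begin{prop}\label{lindeberg}
Fix $0\le s_i<t_i\le T$ and $f_i,g_i\in C(F)$ for $1\le i\le d$, and let $Y^h=(\langle f_i,Z^h_{s_i,t_i}g_i\rangle)_{i\le d}$. Define $\tilde Y^{h'}$ in the same way from a scheme $\tilde Z^{h'}$ with any other choice of noises. If $H:\Rbb^d\to\Rbb$ is bounded with bounded derivatives up to order three, then
\[
\Ebb H(Y^h)-\Ebb H(\tilde Y^{h'})\to0\qquad\text{as }h,h'\to0 .
\]
\end{prop}
\begin{proof}
We may assume that $|f_i|,|g_i|\le1$ and that the two schemes are independent. Fix $\tau\in(0,1)$. Cut $[0,T]$ into at most $T/\tau+2d+1$ slabs of length at most $\tau$, so that every $s_i$ and $t_i$ is an endpoint of a slab. Each $Z^h_{s_i,t_i}$ is a product of independent slab operators. We change these from the second scheme to the first one at a time, in chronological order.

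Consider the change on a slab $[r,r']$, and write $Z=Z^h_{r,r'}$ and $\tilde Z=\tilde Z^{h'}_{r,r'}$. Only the coordinates with $[r,r']\subseteq[s_i,t_i]$ are affected. Such a coordinate changes from $\langle\phi_i,\tilde Z\psi_i\rangle$ to $\langle\phi_i,Z\psi_i\rangle$, where
\[
\psi_i=Z^h_{s_i,r}g_i,\qquad\phi_i=(\tilde Z^{h'}_{r',t_i})^*f_i .
\]
The families $(\phi_i)$ and $(\psi_i)$ and the operators $Z$, $\tilde Z$ are mutually independent.

Any mixed moment $\Ebb[\psi_{i_1}\otimes\dots\otimes\psi_{i_4}]$ is bounded in absolute value by $M_4^m1$, where $m$ is the largest number of steps involved. Indeed, replacing each $g_i$ by $1$ gives the sum of those diagrams in which no particle meets a vertex before its own starting time. The same applies to the $\phi_i$. So by Proposition \ref{moments} all these moments are bounded in $L^9(F^4)$. The mixed second moments are likewise bounded in $L^2(F^2)$.

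Write $\langle\phi_i,Z\psi_i\rangle=Y^0_i+E_i+X_i$, where
\[
Y_i^0=\langle\phi_i,P_{r'-r}\psi_i\rangle,\quad E_i=\langle\phi_i,(\Ebb Z-P_{r'-r})\psi_i\rangle,\quad X_i=\langle\phi_i,(Z-\Ebb Z)\psi_i\rangle .
\]
Define $\tilde E_i$ and $\tilde X_i$ similarly from $\tilde Z$. For an unaffected coordinate, let $Y^0_i$ be its value and set the other terms to zero. We have $\Ebb[E_i^2]\le C\|\Ebb Z-P_{r'-r}\|^2\to0$, and the same for $\tilde E_i$, so these terms may be dropped.

Now expand $H(Y^0+X)$ and $H(Y^0+\tilde X)$ about $Y^0$, and condition on all the other slabs. The first-order terms have conditional mean zero. The conditional covariances of $(X_i,X_j)$ and of $(\tilde X_i,\tilde X_j)$ differ by
\[
\langle\phi_i\otimes\phi_j,\Delta(\psi_i\otimes\psi_j)\rangle,\qquad
\Delta=\Ebb[(Z-\Ebb Z)^{\otimes2}]-\Ebb[(\tilde Z-\Ebb\tilde Z)^{\otimes2}].
\]
The second moment of this difference is
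\[
\big\langle\Ebb[(\phi_i\otimes\phi_j)^{\otimes2}],\ \Delta^{\otimes2}\,\Ebb[(\psi_i\otimes\psi_j)^{\otimes2}]\big\rangle\le C\|\Delta\|^2,
\]
which tends to zero by Proposition \ref{two}. By Corollary \ref{influence}, the third-order remainders are at most
\[
C\,\Ebb\big[|X|^3+|\tilde X|^3\big]\le C(\tau+h+h')^{9/8}.
\]

Summing over the slabs gives
\[
\limsup_{h,h'\to0}\big|\Ebb H(Y^h)-\Ebb H(\tilde Y^{h'})\big|\le C\tau^{1/8},
\]
with $C$ independent of $\tau$. Finally let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The vectors $Y^h$ are bounded in $L^2$. By Proposition \ref{lindeberg} they therefore converge in law, and the limit does not depend on the noises.

With Poisson noise and $h<t-s$, the measure $Z^h_{s,t}(x,y)\mu(dx)\mu(dy)$ is positive and has expected total mass one. So these random measures are tight. The functions $f\otimes g$ span a dense subspace of $C(F^2)$, and hence any finite collection of the measures converges jointly in law. Kolmogorov's extension theorem gives the family $(Z_{s,t})$, which proves (1).

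Independence passes to the limit. For invariance under a time shift $a>0$, take the limit along $h=a/j$ with $j\in\Nbb$. For the composition rule, let $m$ and $m'$ be the numbers of steps in $[r,s]$ and $[s,t]$. By Proposition \ref{two},
\begin{align*}
\Ebb\big[\langle f,Z^h_{s,t}(I-P_\eta)Z^h_{r,s}g\rangle^2\big]
&=\langle M_2^{m'}f^{\otimes2},(I-P_\eta)^{\otimes2}M_2^mg^{\otimes2}\rangle\\
&\to\langle Q_{t-s}f^{\otimes2},(I-P_\eta)^{\otimes2}Q_{s-r}g^{\otimes2}\rangle .
\end{align*}
Since $p_\eta$ is continuous, the random variable on the left is a continuous function of the three measures $Z^h_{r,t}$, $Z^h_{s,t}$ and $Z^h_{r,s}$. By Fatou's lemma, the last expression bounds the mean square error in (2). It tends to zero as $\eta\to0$, which proves (2).

Proposition \ref{moments} bounds the fourth moment of $\langle f,Z^h_{0,t}g\rangle$ uniformly in $h$. So the limit has a finite fourth moment, and the first two moments converge. Now (3) follows from Proposition \ref{two}.

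For (4), let $\phi_a$ be an eigenfunction of $-L$ with eigenvalue $\lambda_a$, and let $t<t'$. Apply Corollary \ref{influence} with $\phi=\phi_a$, $\psi=Z^h_{0,t}g$ and $Z=Z^h_{t,t'}$. Letting $h\to0$ gives
\[
\Ebb\Big[\big(u_{t'}(\phi_a)-e^{-\lambda_a(t'-t)}u_t(\phi_a)\big)^4\Big]\le C(t'-t)^{3/2}
\]
on bounded time intervals. By Kolmogorov's criterion, $u_t(\phi_a)$ has a continuous version. The eigenfunctions include the constants, and by the Feller property they span a dense subspace of $C(F)$. So almost surely the restriction of $u$ to rational times extends to a weakly continuous path, and this extension is a version of $u$.
\end{proof}

\section{The critical point}\label{critical}

The coupling $\beta_h$ was chosen by looking only at second moments. We finish by showing that it marks the actual onset of randomness.

\begin{prop}\label{threshold}
Assume \eqref{small}. Consider the Gaussian scheme with $\beta_h$ replaced by $b\beta_h$, where $b>0$ is fixed, and let $t>0$. Then $\langle f,Z^h_{0,t}g\rangle\to\langle f,P_tg\rangle$ in $L^1$ for all $f,g\in C(F)$ if and only if $b<1$.
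\end{prop}
\begin{proof}
Let $b<1$. The density $n_h$ is replaced by $b^{-2}n_h$, so $D^h_z$ increases by $(b^{-2}-1)hn_h$. This tends to infinity uniformly on $F$. By \eqref{woodbury}, the discrete Laplace transform of the variance of the total mass tends to zero. That variance is non-decreasing in time, so it tends to zero at time $t$. Since $M_2^m-P_{mh}^{\otimes2}$ has a non-negative kernel, the variance of $\langle f,Z^h_{0,t}g\rangle$ also tends to zero.

For $b=1$, Theorem \ref{main} shows that the total mass has a non-constant limit in law. For $b>1$, write $bW=W'+\sqrt{b^2-1}\,W''$ with independent cylindrical Wiener processes $W'$ and $W''$. The conditional expectation of the scheme given $W'$ is the scheme with $b=1$. By Jensen's inequality, $\Ebb|\langle1,Z^h_{0,t}1\rangle-1|$ stays bounded away from zero.
\end{proof}

\begin{rem}
If $d_s\ge4$ then $k^h_z\to\infty$ uniformly, and the first part of this proof shows that the limit is deterministic even for $b=1$. The range between \eqref{small} and $d_s=4$ remains open.
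\end{rem}

\begin{proof}[Proof of Theorem \ref{polymer}]
We use Section \ref{diagrams} with $F=\Zbb$, counting measure, $h=1$, $P_t=\exp(-t(-\Delta)^{\gamma/2})$ and $\nu=1/\gamma$. Let $\xi_k$ give mass $e^{\beta\omega(k,y)-\beta^2/2}$ to the point $y$. Then $W_m=P_{1/2}A_1\cdots A_m1$.

\emph{The hypotheses.} For $\gamma\ge1/2$, the formula
\[
p_t(0,0)=\frac1\pi\int_0^\pi e^{-t(2\sin(r/2))^\gamma}dr
\]
gives $p_t(x,y)\le t^{-\nu}$ for all $t>0$, and $p_t(0,0)\ge t^{-\nu}/(\pi e)$ for $t\ge1$. In particular \eqref{Ha} holds with $C_*=1$.

Put $\sigma^2=e^{\beta^2}-1=1/n$. Expanding in collisions gives
\[
\sup_m\Ebb[W_m(0)^2]=\sum_{r\ge0}\Big(\sigma^2\sum_{k\ge1}p_{2k}(0,0)\Big)^r .
\]
So $\beta_2$ is determined by $n=\sum_{k\ge1}p_{2k}(0,0)$, and strong disorder fails for $\beta<\beta_2$.

Now take $\beta=\beta_2$. For $v\ge1$,
\[
n-\sum_{k\ge1}e^{-k/v}p_{2k}(0,0)\ge c\sum_{k\ge v}k^{-\nu}\ge\frac{c'}{\alpha}v^{-\alpha}
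\]
with absolute constants. By Lemma \ref{laplace}, \eqref{Hb} holds with $\delta=C\alpha$, where $C$ is absolute. Choose $\gamma_0$ so that $\alpha\le\theta$ and $\delta\le\min(\delta_0,1)$ for $\gamma\in(\gamma_0,1)$. Then $\sigma^2\le1$ by \eqref{Hc}. The lognormal cumulants are
\[
\kappa_3=\sigma^4(3+\sigma^2),\qquad\kappa_4=\sigma^6(16+15\sigma^2+6\sigma^4+\sigma^6),
\]
so they satisfy Definition \ref{noise}. From here on constants may depend on $\gamma$.

\emph{Fluctuations of spatial averages.} Let $\Lambda=\lceil m^\nu\rceil$, let $g=\Lambda^{-1}\mathbf 1_{\{1,\dots,\Lambda\}}$, and put $\overline W_j=\langle g,W_j\rangle$. Since $\langle g,P_tg\rangle\le1/\Lambda$ for all $t$, the bound \eqref{pointwise} gives
\[
\Ebb\big[\overline W_m^4\big]\le1+C\Lambda^{-1}\sum_uw(u)\le1+Cm^\nu/\Lambda\le C .
\]
Decomposing according to the first collision gives
\begin{equation}\label{variance}
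\Var(\overline W_j)=\sum_{k=1}^j\|P_kg\|^2\,U_0([0,j-k]).
\end{equation}
For $k\le m$ we have $\|P_kg\|^2\ge c/\Lambda$, by Plancherel's theorem restricted to frequencies below $1/\Lambda$.

The measure $U_0/\sigma^2$ is the renewal measure of a variable $X$ with law $\sigma^2p_{2k}(0,0)$, $k\ge1$. This is a probability distribution because $\beta=\beta_2$, and $\Ebb[X\wedge v]\le Cv^{1-\alpha}$. Wald's identity then gives
\[
U_0([0,v])\ge\frac{\sigma^2v}{\Ebb[X\wedge v]}\ge cv^\alpha .
\]
Hence $\Var(\overline W_m)\ge cm^{1+\alpha}/\Lambda\ge c$ for large $m$. By H\"older's inequality and the fourth moment bound,
\begin{equation}\label{noLLN}
\liminf_{m\to\infty}\Ebb|\overline W_m-1|>0 .
\end{equation}

\emph{Strong disorder.} Suppose that strong disorder fails at some $\beta\ge\beta_2$, so that $a=\Ebb[W_\infty(0)]>0$. We recall the standard argument for uniform integrability \cite{CY06}. The Markov property and Fatou's lemma give $\Ebb[W_\infty(0)\mid\mathcal F_m]\ge aW_m(0)$, where $\mathcal F_m$ is generated by the environment up to time $m$. So $W_m(0)$ is uniformly integrable.

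Splitting the Gaussian variables as in Proposition \ref{threshold} shows that the martingale at $\beta_2$ is a conditional expectation of the martingale at $\beta$. It is therefore also uniformly integrable, and it converges in $L^1$. So at $\beta_2$, for $j\le m$, translation invariance and \eqref{variance} give
\[
\Ebb|\overline W_m-1|\le\Ebb|W_m(0)-W_j(0)|+\big(j\,U_0([0,j])/\Lambda\big)^{1/2}.
\]
Letting $m\to\infty$ and then $j\to\infty$ contradicts \eqref{noLLN}.
\end{proof}

\end{document}
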